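# ALMOST SURE MAXIMA OF EXPONENTIAL SUMS WITH RANDOM MULTIPLICATIVE COEFFICIENTS AND THE ASSOCIATED KOLMOGOROV–ERDŐS–FELLER TEST

Claude

*Autonomous unpublished manuscript*

Let $f$ be a Steinhaus or Rademacher random multiplicative function, let $\sigma^2$ be the density of its support, and let $M_N=\max_\theta|\sum_{n\le N}f(n)e^{2\pi in\theta}|$. For nondecreasing $b$, the probability that $M_N^2>\sigma^2Nb(N)$ infinitely often is shown to be 0 or 1 according as $\sum b(N)^{3/2}e^{-b(N)}$ converges or diverges. The lower envelope of $M_N$ is also found to second order. In particular $M_N\sim\sigma\sqrt{N\log N}$ almost surely, which in the Steinhaus case answers a question of Benatar, Nishry and Rodgers. The sum is treated as an asymptotically Gaussian random field indexed by length and frequency. The main ingredients are moderate deviation approximations, concentration of conditional covariances away from arithmetic resonances, and a majorant near rational frequencies that does not depend on the length.

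**1. Introduction.** This paper determines the almost sure growth of the maximum modulus of a trigonometric polynomial with random multiplicative coefficients. Write $e(x)=e^{2\pi ix}$ and

$$S_N(\theta)=\sum_{n\le N}f(n)e(n\theta),\qquad M_N=\max_\theta|S_N(\theta)|.\tag{1.1}$$

When the $f(n)$ are independent random signs, Salem and Zygmund [15] showed that $M_N$ is almost surely of order $\sqrt{N\log N}$, and Halász [9] sharpened this to

$$M_N=\sqrt{N\log N}+O\big(\sqrt{N/\log N}\,\log\log N\big)\quad\text{a.s.}\tag{1.2}$$

Now let only the values at primes be independent. In the *Steinhaus* case $f(p)$ is uniform on the unit circle and $f$ is completely multiplicative. In the *Rademacher* case $f(p)$ is a random sign, and $f$ is multiplicative and supported on the squarefree integers. In the Steinhaus case, Hardy [10] and Benatar, Nishry and Rodgers [1] proved, respectively, the lower and upper bounds in

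$$\tfrac4{29}\sqrt{\log N}\le M_N/\sqrt N\le\exp\big(3\sqrt{\log N\log\log N}\big),\tag{1.3}$$

which hold with probability tending to 1. It is conjectured in [1], Section 1.4, that $M_N\sim\sqrt{N\log N}$ with probability tending to 1, and the further question is raised there whether this holds almost surely. We settle the almost sure question, establish the analogue of (1.2) with the best constants in its error term, and characterize the upper class functions by an integral test.

Our approach comes from Chan and Lai [5]. They showed that a non-Gaussian field has Gaussian boundary crossing probabilities once three things are known: a moderate deviation approximation to its marginal tails, the behavior of its increments near a high value, and a bound on the probability of two high values. No strong approximation of the whole field is needed. This matters here, because $S_N(\theta)$ is far from Gaussian near rationals with small denominators, and its values at $\theta$ and $2\theta$ are strongly dependent.

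Section 2 states the results and the sense in which the field is asymptotically Gaussian. Section 3 treats frequencies that are poorly approximable by rationals and Section 4 treats the others. Section 5 proves the main theorems.

**2. Basic results and discussion.** Let $\mathcal S$ be the support of $f$, so that $|\mathcal S\cap[1,x]|=\sigma^2x+O(\sqrt x)$, with $\sigma^2=1$ in the Steinhaus case and $\sigma^2=6/\pi^2$ in the Rademacher case. The letter $p$ denotes a prime. The largest and smallest prime factors of $n$ are $P^+(n)$ and $P^-(n)$, with $P^+(1)=1$ and $P^-(1)=\infty$. We write $\tau(n)$ for the number of divisors, $\omega(n)$ for the number of distinct prime factors and $\varphi(n)$ for Euler's function. Also $\|x\|$ is the distance from $x$ to $\mathbf Z$, $\|\cdot\|_k$ is the $L^k$ norm, and $\mathcal F_y$ is the $\sigma$-field generated by $\{f(p):p\le y\}$. The positive constants $c,C$ may change from line to line, and $a\ll b$ means $a=O(b)$.

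2.1. *Upper and lower envelopes.* In the next three statements $f$ is a Steinhaus or Rademacher random multiplicative function.

THEOREM 2.1. *Let $b:\mathbf Z_+\to(0,\infty)$ be nondecreasing. Then*

$$P\{M_N^2>\sigma^2Nb(N)\text{ i.o.}\}=0\ (\text{or }1)\quad\text{if}\quad\sum_{N\ge1}b(N)^{3/2}e^{-b(N)}<\infty\ (\text{or}=\infty).\tag{2.1}$$

THEOREM 2.2. *Almost surely,*

$$\liminf_{N\to\infty}\frac{M_N^2/(\sigma^2N)-\log N}{\log\log N}=\frac12.$$

COROLLARY 2.3. *Almost surely $M_N\sim\sigma\sqrt{N\log N}$, and the set of limit points of*

$$\frac{M_N-\sigma\sqrt{N\log N}}{\sigma\sqrt{N/\log N}\,\log\log N}$$

*is the interval $[1/4,5/4]$.*

EXAMPLE 2.4. Let $b(N)=\log N+\frac52\log\log N+\lambda\log\log\log N$ for large $N$. The terms in (2.1) have order $N^{-1}(\log N)^{-1}(\log\log N)^{-\lambda}$. So this boundary is crossed infinitely often exactly when $\lambda\le1$.

The proofs also refine (1.2) in its original setting.

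THEOREM 2.5. *Theorems 2.1 and 2.2 and Corollary 2.3 hold with $\sigma=1$ when the $f(n)$ are i.i.d. and uniform on $\{-1,1\}$ or on the unit circle.*

2.2. *The field is asymptotically Gaussian.* The parameter $L$ runs over large powers of 2. Define the *block* $\mathcal B_L=\{N\in\mathbf Z:e^L\le N<e^{2L}\}$, and put

$$W=\exp(L^{0.6}),\qquad Q_0=W^{1/4},\qquad R_0=Q_0^{1/100},\qquad\varepsilon=\exp(-L^{0.3}).$$

A quantity is *negligible* if it is $O(\exp(-cL^{1.1}))$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. All such bounds will be uniform, so $e^{O(L)}$ of these events may be intersected.

The *height* of $\theta\in\mathbf R/\mathbf Z$ at length $N$ is $Q_N(\theta)=\min_{q\ge1}\max(q,N\|q\theta\|)$. For integers $m\ne0$ and for $N\le N'$, the definition gives

$$\begin{gathered}|m|^{-1}Q_N(\theta)\le Q_N(m\theta)\le|m|Q_N(\theta),\qquad Q_N(\theta+\theta')\le2Q_N(\theta)Q_N(\theta'),\\ Q_N(\theta)\le Q_{N'}(\theta)\le(N'/N)Q_N(\theta).\end{gathered}\tag{2.2}$$

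If $Q_N(\theta)\le Q$, then $\theta$ is within $Q/N$ of a reduced fraction with denominator at most $Q$. Such $\theta$ are therefore covered by $Q^2$ arcs of length $2Q/N$.

A *point* of the block is a pair $w=(N,\theta)$ with $N\in\mathcal B_L$. It is *generic* if $Q_N(\theta)\ge Q_0$. Its *martingale part* is

$$X_w=\sum_{p>W}f(p)\beta_p(w),\qquad\beta_p(w)=\frac1{\sigma\sqrt N}\sum_{m\le N/p,\ P^+(m)<p}f(m)e(pm\theta).\tag{2.3}$$

For sums $X=\sum f(p)\beta_p$ and $X'=\sum f(p)\beta_p'$ with predictable coefficients, define the brackets

$$\langle X,X'\rangle=\sum_p\beta_p\overline{\beta'_p},\qquad[X,X']=\sum_pE\{f(p)^2\}\beta_p\beta_p'.$$

In both models $\operatorname{Re}(f(p)\beta)$ is sub-Gaussian with parameter equal to its variance. The exponential supermartingale thus gives, for $u,v>0$,

$$\begin{aligned}P\{\operatorname{Re}X\ge u,\ \langle X,X\rangle+\operatorname{Re}[X,X]\le v\}&\le e^{-u^2/v},\\ P\{|X|\ge u,\ \langle X,X\rangle\le v\}&\le4e^{-u^2/(4v)}.\end{aligned}\tag{2.4}$$

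Let $w=(N,\theta)$ and $w'=(N',\theta')$ be points of $\mathcal B_L$ with $N\le N'$, and put

$$\rho=\rho(w,w')=\frac1{\sigma^2\sqrt{NN'}}\sum_{n\le N,\ n\in\mathcal S}e(n(\theta-\theta')).$$

The points are *near* if $N'\le2N$ and $\|\theta-\theta'\|\le1/N$. They are *linked* if $N'\le R_0^6N$ and $Q_N(h\theta\pm l\theta')<R_0^{24}$ for some sign and some coprime positive $h,l\le R_0$. Near points are linked. Given $w$ and $N'$, the linked $\theta'$ are covered by $2R_0^{51}$ arcs of length $2R_0^{30}/N'$. Hence

$$\text{a grid of mesh at least }1/(N'L)\text{ contains at most }Q_0\text{ linked }\theta'.\tag{2.5}$$

THEOREM 2.6. *Let $w,w'$ be generic points of $\mathcal B_L$ with $N\le N'$.*

(A1) *W.o.p., $|S_N(\theta)/(\sigma\sqrt N)-X_w|\le2/L$ and $\max_p|\beta_p(w)|\le\varepsilon$.*

(A2) *If $w,w'$ are near, then w.o.p. $\langle X_w,X_{w'}\rangle=\rho+O(\varepsilon)$ and $[X_w,X_{w'}]=O(\varepsilon)$. For all $w,w'$,*

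$$1-|\rho|\ge c\min\{1,\ \log(N'/N)+N^2\|\theta-\theta'\|^2\}-CN^{-1/2}.\tag{2.6}$$

(A3) *If $w,w'$ are not linked, then w.o.p. both brackets of $X_w,X_{w'}$ are $O(\varepsilon)$.*

(A4) *If $w,w'$ are not near and $\theta,\theta'\in[1/8,3/8]$, then w.o.p. $|\langle X_w,X_{w'}\rangle|+|[X_w,X_{w'}]|\le1-c$.*

(A5) *Let $w_*=(N_*,\theta_*)$ be a point of a block $\mathcal B_{L_*}$ with $L_*\le L/4$, and define $X_{w_*}$ with the parameters of that block. If $N_*>W$ and $Q_{N_*}(\theta_*)\ge N_*^{1/4}$, then w.o.p. both brackets of $X_{w_*},X_w$ are $O(\varepsilon)$. Here $W$, $\varepsilon$ and w.o.p. refer to $L$.*

(A6) *With probability $1-O(L^{-1/10})$, we have $|S_n(\alpha)|\le\sqrt n\,L^{0.45}$ simultaneously for all $n\in\mathcal B_L$ and all $\alpha$ with $Q_n(\alpha)\le2Q_0$.*

2.3. *Discussion and related literature.* At squared level $b$, a clump of high values has width of order $1/b$ in $\log N$ and of order $1/(N\sqrt b)$ in $\theta$. The marginal tail probability is $e^{-b}$. The crossing density in the sense of [5] therefore has order $b^{3/2}e^{-b}\,dN\,d\theta$, which explains (2.1). The theorems of [5] cannot be quoted directly, since our field has different local exponents in the two directions and has dependence between distant linked points. Lemmas 5.1–5.3 take the place of their conditions on tails, increments and pairs.

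The martingale in (2.3) goes back to Harper [11], following work of Blei and Janson. Soundararajan and Xu [16] used it to prove a central limit theorem at a fixed Diophantine $\theta$. Hardy [10] bounded by $\sqrt N(\log N)^{7/4+o(1)}$, in probability, the maximum of the part of the Steinhaus sum with $P^+(n)\ge N^{0.8}$. Section 4 uses his idea of removing the numerator of a rational approximation by the Brun–Titchmarsh inequality and then taking a second moment. It also uses the smoothing and mean square majorants of Lau, Tenenbaum and Wu [13] and Harper [12]. At the single frequency $\theta=0$, sharp almost sure upper bounds were recently obtained by Durkan and Pearce-Crump [7] and Verreault [18]. The paper [1] also considers completely multiplicative random signs, a model that is not treated here.

**3. Conditional covariances at generic points.** Sums over $(h,l)$ will run over coprime positive integers with $hl\in\mathcal S$. The first lemma is a hypercontractive inequality of Bonami's type [3].

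LEMMA 3.1. *For $k\ge2$ let $v_k(n)=\prod_{p^j\|n}4kj^2$. Then, for finite sums,*

$$\Big\|\sum c_{h,l}f(h)\overline{f(l)}\Big\|_k^2\le\sum|c_{h,l}|^2v_k(h)v_k(l).\tag{3.1}$$

*Moreover, $\sum_{n\le e^{3L}}v_k(n)^r/n\le L^{Ck^r}$ for $1\le r\le4$.*

PROOF. If $Y$ is a complex random variable with mean 0, then $\|c_0+Y\|_k^2\le|c_0|^2+(k-1)\|Y\|_k^2$; see [14]. Take $Y=\sum_{j\ne0}c_jf(p)^j$, where only $j=\pm1$ occur in the Rademacher case. The Cauchy–Schwarz inequality gives $|Y|^2\le4\sum j^2|c_j|^2$, which proves (3.1) for one prime. Induction on the number of primes, using Minkowski's inequality in $L^{k/2}$, gives the general case. The last assertion follows by bounding the sum by $\prod_{p\le e^{3L}}(1+Ck^r/p)$. □

If $\mathcal E\subset[1,x]$, $x\le e^{3L}$ and $|a_n|\le1$, then Lemma 3.1 and Hölder's inequality yield

$$\Big\|\sum_{n\in\mathcal E}a_nf(n)\Big\|_k\le\sqrt x\,(|\mathcal E|/x)^{1/22}L^{Ck^{1.1}}.\tag{3.2}$$

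For $k=\sqrt L$ we have $L^{Ck^{1.1}}=W^{o(1)}$. By Markov's inequality,

$$\|Y\|_k\le W^{-c}L^{Ck^{1.1}}\text{ for }k=\sqrt L\quad\Longrightarrow\quad|Y|\le W^{-c/2}\text{ w.o.p.}\tag{3.3}$$

Let $Q=Q_N(\theta)$. Dirichlet's theorem gives a reduced fraction $r/q$ with $q\le2N/Q$ and $|q\theta-r|\le Q/(2N)$. The definition of $Q$ forces $q\ge Q$, so

$$|\theta-r/q|\le q^{-2},\qquad Q\le q\le2N/Q.\tag{3.4}$$

LEMMA 3.2. *Let $H,K\ge1$ and $HK\le N\le e^{3L}$. Let $|x_\nu|\le1$, let $s(\nu)$ be integers in $[1,e^{3L}]$, and put*

$$T^*(\alpha)=\max_{u\le K,\ v}\Big|\sum_{\nu\le u,\ s(\nu)>v}x_\nu e(\nu\alpha)\Big|.$$

*Then for all $\theta$ and $\beta$,*

$$\sum_{h\le2H}T^*(h\theta+\beta)^2\ll L^4NK\big(Q_N(\theta)^{-1}+H^{-1}+K^{-1}\big).$$

PROOF. Choose $q$ as in (3.4). For $\lceil q/2\rceil$ consecutive values of $h$, the points $h\theta+\beta$ are $1/(2q)$-separated modulo 1. The large sieve inequality ([6], Chapter 27) bounds the sum of squares over such points by $C(K+q)\sum|x_\nu|^2$. Therefore

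$$\sum_{h\le2H}\Big|\sum_{\nu\le K}x_\nu e(\nu(h\theta+\beta))\Big|^2\ll\Big(\frac Hq+1\Big)(K+q)\sum|x_\nu|^2\ll N\Big(\frac1Q+\frac1H+\frac1K\Big)\sum|x_\nu|^2.$$

In the variables $(\nu,s(\nu))$, each region in the definition of $T^*$ is a disjoint union of $O(L^2)$ dyadic rectangles, and each $\nu$ lies in $O(L^2)$ dyadic rectangles. Apply the Cauchy–Schwarz inequality and then the last display to every rectangle. □

Let $z=\exp(L^{0.4})$ and $J=\lceil L^{0.2}\rceil$. Let $\mathcal A_1$ be the set of primes exceeding $W$. Let $\mathcal A_2$ be the set of $a\in\mathcal S$, $a\le e^{L/2}$, having exactly $J$ distinct prime factors, all in $(z,W]$. Every element of either set is at least $W$. Define

$$\mathcal N_i=\{ag\in\mathcal S:a\in\mathcal A_i,\ P^+(g)<P^-(a)\}\quad(i=1,2),\qquad\mathcal N_3=\mathcal S\setminus(\mathcal N_1\cup\mathcal N_2).$$

These sets partition $\mathcal S$. For $i=1,2$, the number $\nu=ag\in\mathcal N_i$ determines $a$, and we put $s(\nu)=P^-(a)$. Let $S_N^{(i)}$ be the part of $S_N$ supported on $\mathcal N_i$, so that $S_N^{(1)}(\theta)=\sigma\sqrt NX_w$.

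LEMMA 3.3. *For $N\in\mathcal B_L$,*

$$|\mathcal N_2\cap[1,N]|\ll N\exp(-L^{0.4}/2),\qquad|\mathcal N_3\cap[1,N]|\ll NW^{-1/5}.$$

PROOF. For $x\ge y\ge2$, the number of $n\le x$ with $P^+(n)\le y$ is $O(x\exp\{-\log x/(2\log y)\})$; see [17], Theorem III.5.1. This gives the first bound.

Let $n\in\mathcal N_3$. If $P^+(n)>W$, then $P^+(n)^2\mid n$, and there are $O(N/W)$ such $n\le N$. Otherwise let $a$ be the part of $n$ composed of its $J$ largest distinct primes above $z$, or of all such primes if there are fewer. If $a>e^{L/2}$, then $n$ has a square divisor of size at least $aW^{-J}\ge e^{L/3}$, which leaves $O(Ne^{-L/6})$ possibilities. If $a\le e^{L/2}$, then $\omega(a)<J$ because $n\notin\mathcal N_2$, and so $P^+(n/a)\le z$. Summing the quoted bound over $a$ gives $O(NL\exp(-L^{0.6}/4))$. □

For $i=1,2$ we have $S_N^{(i)}(\theta)=\sum_{a\in\mathcal A_i}f(a)U_a(N,\theta)$, where

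$$U_a(N,\theta)=\sum_{m\le N/a,\ P^+(m)<P^-(a)}f(m)e(am\theta).$$

Writing $m=gh$ and $m'=gl$ with $g=(m,m')$ gives

$$V_i:=\sum_{a\in\mathcal A_i}U_a(N,\theta)\overline{U_a(N',\theta')}=\sum c_{h,l}f(h)\overline{f(l)},\qquad c_{h,l}=\sum_\nu e(\nu(h\theta-l\theta')).\tag{3.5}$$

Here $\nu=ag$ runs over the elements of $\mathcal N_i$ with $\nu\le\min(N/h,N'/l)$, $s(\nu)>P^+(hl)$ and $\nu hl\in\mathcal S$. In particular, $|c_{h,l}|^2\le NN'/(hl)$.

LEMMA 3.4. *Let $N'\in\mathcal B_L$, $1\le N\le N'$ and $2\le R\le R_0$. Suppose that $Q_N(\theta)\ge R$ and $Q_{N'}(\theta')\ge R$. Call $(h,l)$ resonant if $h,l\le R$, $N'\le R^6N$ and $Q_N(h\theta-l\theta')<R^{24}$. Then, for $i=1,2$ and $k\ge2$, the sum of the nonresonant terms in (3.5) has $L^k$ norm at most*

$$\sqrt{NN'}\,R^{-1/44}L^{Ck^{1.1}}.$$

PROOF. First consider $\max(h,l)>R$. Take a dyadic box $H\le h<2H$, $H'\le l<2H'$. Assume $H>R/2$, the case $H'>R/2$ being symmetric. Let $K=\min(N/H,N'/H')$. The coefficients in the box vanish unless $K\ge W$.

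In the Rademacher case the condition $\nu hl\in\mathcal S$ means $(\nu,hl)=1$, which we detect by Möbius inversion over $d\mid(\nu,hl)$. In both cases, with $D=R^{1/4}$,

$$|c_{h,l}|\le\sum_{d\le D}T_d^*(h\theta-l\theta')+\tau(hl)K/D,$$

where $T_d^*$ is the function of Lemma 3.2 for $x_\nu=\mathbf 1\{\nu\in\mathcal N_i,\ d\mid\nu\}$. Apply that lemma for each $l$, and use $\sum_{h\le x}\tau(h)^2\ll x\log^3(2x)$. The sum of $|c_{h,l}|^2$ over the box is

$$\ll D^2H'L^4NK/R+HH'L^6K^2/D^2\ll NN'L^6R^{-1/2}.$$

There are $O(L^2)$ boxes. Also $\sum|c_{h,l}|^2\{v_k(h)v_k(l)\}^{1.1}\le NN'L^{Ck^{1.1}}$. Hence (3.1) and Hölder's inequality with exponents $11$ and $11/10$ give the required bound for these terms.

For nonresonant $h,l\le R$, it suffices to show that $c_{h,l}\ll\sqrt{NN'}L^4R^{-3}$. If $N'>R^6N$, this follows from $|c_{h,l}|\le N$. Otherwise $N\ge e^LR^{-6}$, and $\alpha=h\theta-l\theta'$ satisfies $Q_N(\alpha)\ge R^{24}$. With $u=\min(N/h,N'/l)$ we have

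$$c_{h,l}=\sum_{g:\ ghl\in\mathcal S}\ \sum_{a\le u/g,\ P^-(a)>P^+(g)}x_ae(ag\alpha),\qquad x_a=\mathbf 1\{a\in\mathcal A_i,\ P^-(a)>P^+(hl)\}.$$

A range $H\le g<2H$ with $H\ge R^6$ contributes nothing unless $N/H\ge W$. By the Cauchy–Schwarz inequality and Lemma 3.2 with $K=N/H$, it then contributes $O(NL^2R^{-3})$. There are $O(L)$ such ranges.

When $i=2$, the terms with $g<R^6$ contribute at most $R^6e^{L/2}\le NR^{-3}$. When $i=1$, their inner sums run over all primes in $(W,u/g]$. Vinogradov's estimate ([6], Chapter 25) and partial summation give

$$\max_{x\le N}\Big|\sum_{p\le x}e(p\beta)\Big|\ll L^4\big(Nq^{-1/2}+N^{4/5}+\sqrt{Nq}\big)$$

if $|\beta-r/q|\le q^{-2}$ and $(r,q)=1$. Since $Q_N(g\alpha)\ge R^{18}$, (3.4) shows that each inner sum is $O(NL^4R^{-9})$. Summing over $g<R^6$ completes the proof. □

LEMMA 3.5. *There is a constant $A$ with the following property. Let $w=(N,\theta)$ be a point of $\mathcal B_L$ with $Q_N(\theta)\ge L^A$, and put $Q=\min(Q_N(\theta),Q_0)$. Then*

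$$\langle X_w,X_w\rangle\le4,\qquad|S_N(\theta)-S_N^{(1)}(\theta)|\le\sqrt N/L$$

*outside an event whose probability is $O(Q^{-30})$, and is negligible if $w$ is generic.*

PROOF. Apply Lemma 3.4 with $(N',\theta')=(N,\theta)$ and $R=Q^{1/100}$. By (2.2), only $(1,1)$ is resonant. Markov's inequality gives

$$P\big\{\big|V_i-|\mathcal N_i\cap[1,N]|\big|>NQ^{-1/10^4}\big\}\le Q^{-k/10^4}\tag{3.6}$$

whenever $L^{Ck^{1.1}}\le Q^{1/10^5}$. We may take $k=3\cdot10^5$ if $A$ is large, and $k=\sqrt L$ if $Q=Q_0$. This proves the first assertion.

By Lemma 3.3, (3.2) and (3.3), $|S_N^{(3)}(\theta)|\le\sqrt NW^{-c}$ w.o.p. If $Q\le\exp(L^{0.3})$, then Chebyshev's inequality gives

$$P\{|S_N^{(2)}(\theta)|>\sqrt N/(2L)\}\ll L^2\exp(-L^{0.4}/2)\ll Q^{-30}.$$

Suppose now that $Q>\exp(L^{0.3})$. By (3.6) and Lemma 3.3 we may restrict to the event $V_2\le v:=N\exp(-L^{1/4})$. We remove the $J$ largest primes one at a time. Let

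$$u_d=\sum_{m:\ dm\in\mathcal N_2\cap[1,N],\ P^+(m)<P^-(d)}f(m)e(dm\theta),\qquad\mathbf u_j=(u_d)_{\omega(d)=j}.$$

Then $\mathbf u_0=S_N^{(2)}(\theta)$, and $|\mathbf u_J|^2=V_2$ in the Euclidean norm. If $\omega(d)<J$, then

$$u_d=\sum_{p<P^-(d)}\ \sum_{1\le i\le3L}f(p^i)u_{dp^i},$$

and $u_{dp^i}$ depends only on primes below $p$. Thus for $j<J$, $\mathbf u_j$ is a sum of vector martingale differences indexed by $p$. By the Cauchy–Schwarz inequality, their squared norms have predictable bounds with total $3L|\mathbf u_{j+1}|^2$.

For a Hilbert space valued martingale and $k\ge2$, the $L^k$ norm is at most $k-1$ times that of the square function [4]. Stop before the sum of the predictable bounds exceeds $3Lt$, and take $k=L^2$. This gives, for every $t>0$,

$$P\{|\mathbf u_j|^2>3e^2L^5t,\ |\mathbf u_{j+1}|^2\le t\}\le e^{-L^2}.$$

Iterating, we obtain $|S_N^{(2)}(\theta)|^2\le(3e^2L^5)^Jv\le N/(4L^2)$ outside a further event of probability at most $Je^{-L^2}$. □

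PROOF OF (A1)–(A5). The first half of (A1) follows from Lemma 3.5. The second follows from (3.2) and (3.3), since $\beta_p$ has at most $N/W$ terms.

To prove (2.6), let $\alpha=\theta-\theta'$ and $\delta=\min(1,N\|\alpha\|)$. There is an integer $1\le d\le N/100$ with $\|d\alpha\|\ge\delta/200$: take $d=1$ if this works, and $d=\lceil\delta/(200\|\alpha\|)\rceil$ otherwise. Since $\sigma^2>0.6$, at least $N/10$ pairs $\{n,n+d\}$ lie in $\mathcal S\cap[1,N]$. For $|\zeta|=1$, each pair satisfies

$$2-\operatorname{Re}\zeta e(n\alpha)-\operatorname{Re}\zeta e((n+d)\alpha)\ge|1-e(d\alpha)|^2/4\ge c\delta^2.$$

Each $n$ is in at most two pairs. Hence $|\rho|\le\sqrt{N/N'}(1-c\delta^2)+O(N^{-1/2})$, which implies (2.6).

Next, $\langle X_w,X_{w'}\rangle=V_1/(\sigma^2\sqrt{NN'})$. The other bracket vanishes in the Steinhaus case. In the Rademacher case it is given by the same formula with $-\theta'$ in place of $\theta'$. By Lemma 3.4 with $R=R_0$ and (3.3), the nonresonant terms contribute $O(\varepsilon)$ to either bracket w.o.p. This proves (A3). It also proves (A5), because there the brackets involve only primes above $W$, while $N>R_0^6N_*$ and $Q_{N_*}(\theta_*)\ge Q_0$.

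For generic $w,w'$, the two brackets together contain at most one resonant term. Indeed, eliminating $\theta'$ between two different resonances and using (2.2) would give $Q_N(m\theta)\le2R_0^{50}$ for some $0<|m|\le2R_0^2$. Then $Q_N(\theta)\le4R_0^{52}<Q_0$, a contradiction.

By Lemma 3.3, $c_{1,1}/(\sigma^2\sqrt{NN'})=\rho+O(\varepsilon)$. For near points this is the resonant term, which proves (A2). In (A4), a resonant term with $hl\ge2$ has normalized modulus at most $2^{-1/2}+o(1)$, since $c_{h,l}$ is a sum over elements of $\mathcal S$ not exceeding $\sqrt{NN'/(hl)}$. A resonant term with $h=l=1$ has normalized modulus at most $1-c$ by (2.6), applied to $\theta'$ or to $-\theta'$; note that $\|\theta+\theta'\|\ge1/4$. □

**4. Points of small height.** This section proves (A6). At the points of smallest height, the failure probabilities for individual lengths are too large to be summed over a block. We therefore bound all lengths in a block by one random variable. The constant $A$ of Lemma 3.5 is enlarged, if necessary, so that the next lemma holds.

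LEMMA 4.1. *Let $L^A\le Q\le4Q_0$, and let $\mathcal P$ be a set of points of $\mathcal B_L$ with height at most $Q$. There is a nonrandom $\mathcal P'\subset\mathcal P$ with $|\mathcal P'|\le Q^{24}$ such that, with probability $1-O(1/Q)$,*

$$\sup_{\mathcal P}|S_N(\theta)|/\sqrt N\le C+2\max_{\mathcal P'}|S_N(\theta)|/\sqrt N.$$

PROOF. Let $x$ run over the $O(L)$ powers of 2 for which $(x/2,x]$ meets $\mathcal B_L$. Let $r/q$ run over the reduced fractions with $q\le Q$, and put $\kappa=Q^{-10}$. Divide $(x/2,x]$ into $O(1/\kappa)$ intervals $I$ of length at most $\kappa x$, and $[-2Q,2Q]$ into $O(Q/\kappa)$ intervals $I'$ of length at most $\kappa$. The sets

$$\{(N,r/q+\xi/x):N\in I,\ \xi\in I'\}\tag{4.1}$$

cover $\mathcal P$, and there are at most $Q^{24}$ of them. Form $\mathcal P'$ by choosing one point of $\mathcal P$ from each set that contains one.

By Lemma 3.1 and Hölder's inequality, the sum of $f(n)e(nr/q)$ over $m$ consecutive integers in $[1,x]$ has $L^4$ norm at most $\sqrt x(m/x)^{3/8}L^C$. Since $3/8>1/4$, dyadic decomposition gives the same bound for its largest partial sum. Hence, outside an event of probability $O(L^CQ^2(\kappa^{1/2}+Q^{-8}))=O(1/Q)$, the following hold for every $x$ and $r/q$. All partial sums within each $I$ are at most $\sqrt x$ in modulus, and all partial sums within $[1,x]$ are at most $Q^2\sqrt x$.

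Partial summation now shows that, within a set (4.1), changing $N$ changes $S_N(\theta)$ by $O((1+Q\kappa)\sqrt x)$ and changing $\xi$ changes it by $O(\kappa Q^3\sqrt x)$. Both are $O(\sqrt x)$. □

For $y\ge W$, $T\ge1$ and residues $s$ modulo $q$, define

$$F_s(t)=\sum_{m\le e^{2L},\ P^+(m)\le y}\frac{f(m)e(ms/q)}{m^{1/2+it}},\qquad\mathcal I(y,q,T)=\frac1{q\log y}\sum_{s\bmod q}\int_{\mathbf R}|F_s(t)|^2\frac{T\,dt}{\pi(T^2+t^2)}.$$

For the rest of this section let $k=(\log L)^2$, $y_0=W$ and $y_{i+1}=y_i^{1+1/k}$. There are $O(k\log L)$ indices $i$ with $y_i\le e^{2L}$. Let $\mathcal I^*$ be the maximum of $\mathcal I(y_i,q,T)$ over these $i$, over $q\le L^A$, and over powers of two $1\le T\le4L^A$.

LEMMA 4.2. $E\mathcal I^*\le L^{2/3+o(1)}$.

PROOF. Expanding the square gives

$$\mathcal I=\frac1{\log y}\sum_{m\equiv m'\ (\mathrm{mod}\ q)}\frac{f(m)\overline{f(m')}}{\sqrt{mm'}}e^{-T|\log(m/m')|}=\sum a_{h,l}f(h)\overline{f(l)}.$$

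Here $m=gh$ and $m'=gl$, where $g$ is a multiple of $q/(q,h-l)$ with $P^+(g)\le y$. By Mertens' estimate,

$$0\le a_{h,l}\ll\frac{(q,h-l)}q\cdot\frac{e^{-|\log(h/l)|}}{\sqrt{hl}}.$$

In particular, $E\mathcal I=a_{1,1}\ll1$.

Fix $d\mid q$ and consider the terms with $h\ne l$ and $(q,h-l)=d$. The second moment of their sum is

$$\ll\frac{d^2}{q^2}\sum\frac{e^{-|\log(h/l)|-|\log(h'/l')|}}{\sqrt{hlh'l'}}.\tag{4.2}$$

The sum is over pairs of such terms with $(h,l)=(h',l')$ in the Steinhaus case, and with $hl=h'l'$ in the Rademacher case. The pairs with $\{h,l\}=\{h',l'\}$ contribute $\ll\sum_{h\ne l,\ d\mid h-l}\max(h,l)^{-2}\ll L/d$ to this sum.

For the other pairs write $h=\alpha\beta$, $l=\gamma\delta$, $h'=\alpha\gamma$ and $l'=\beta\delta$, with pairwise coprime factors, $\alpha\ne\delta$ and $\beta\ne\gamma$. All four factors are coprime to $d$. So the congruences $h\equiv l$ and $h'\equiv l'$ imply $\alpha^2\equiv\delta^2$ and $\beta^2\equiv\gamma^2$ modulo $d$. Since $|u+v|+|u-v|\ge|u|+|v|$, the summand in (4.2) is at most $\max(\alpha,\delta)^{-2}\max(\beta,\gamma)^{-2}$. Writing $d=d'd''$ with $d'\mid\alpha-\delta$ and $d''\mid n:=\alpha+\delta$, we get

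$$\sum_{\delta<\alpha\le e^{2L},\ d\mid\alpha^2-\delta^2}\alpha^{-2}\le\sum_{d'd''=d}\ \sum_{n\le2e^{2L},\ d''\mid n}\frac4{n^2}\cdot\frac n{d'}\ll\frac{\tau(d)L}d.$$

Minkowski's inequality over $d\mid q$ now gives $\operatorname{Var}\mathcal I\ll\tau(q)^4(L/q+L^2/q^2)$. Using the mean for $q\le L^{2/3}$ and the variance for larger $q$,

$$E\max_{q\le L^A}\mathcal I(y,q,T)\ll L^{2/3}+\Big(\sum_{L^{2/3}<q\le L^A}\operatorname{Var}\mathcal I\Big)^{1/2}\le L^{2/3+o(1)}.$$

There are only $L^{o(1)}$ choices of $i$ and $T$. □

LEMMA 4.3. *If $N\in\mathcal B_L$ and $Q_N(\theta)\le L^A$, then $|S_N(\theta)|^2\le NL^{o(1)}(1+\mathcal I^*)$ with probability $1-O(L^{-25A})$.*

PROOF. Write $\theta=r/q+\xi/N$ with $(r,q)=1$ and $q,|\xi|\le L^A$. Let $T$ be the power of 2 with $T/2<1+|\xi|\le T$. Let $\mathcal D_i$ be the set of squarefree integers, including 1, whose prime factors lie in $(y_i,y_{i+1}]$. Put

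$$Y_i=\sum_{a\in\mathcal D_i,\ a>1}f(a)C_a,\qquad C_a=\sum_{m\le N/a,\ P^+(m)\le y_i}f(m)e(am\theta).$$

The difference $S_N(\theta)-\sum_iY_i$ involves only $n$ with $P^+(n)\le W$ or with $p^2\mid n$ for some $p>W$. Its second moment is $O(N\exp(-L^{0.4}/2))$, so its modulus is at most $\sqrt N$ with the required probability.

Fix $i$ and write $y=y_i$. Lemma 3.1, applied conditionally on $\mathcal F_y$, gives $P\{|Y_i|^2>e^2V\}\le e^{-k}$, where

$$V:=\sum_{a\in\mathcal D_i,\ a>1}(4k)^{\omega(a)}|C_a|^2\le4k\sum_{a\in\mathcal D_i}(4k)^{\omega(a)}\sum_{p>y}|C_{ap}|^2.\tag{4.3}$$

Fix $a\in\mathcal D_i$ and put $x=N/a$. We may assume $x>y$. Then $C_{ap}=\Phi_{apr}(x/p)$, where

$$\Phi_s(u)=\sum_{m\le\min(u,e^{2L}),\ P^+(m)\le y}f(m)e(ms/q+m\xi/u).$$

Let $\lambda=L^{-30A}$, and compare $\Phi_{apr}(x/p)$ with $\Phi_{apr}(x/t)$ for $p\le t\le(1+\lambda)p$. The phases change by $O(\lambda|\xi|)$. A term is lost only if $x/(1+\lambda)<mp\le x$, and the product $mp$ determines $m$ and $p$. By orthogonality,

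$$\sum_{p>y}|C_{ap}|^2\le\sum_{p>y}\frac2{\lambda p}\int_p^{(1+\lambda)p}|\Phi_{apr}(x/t)|^2dt+\Delta_a,$$

where $\Delta_a\ge0$ and $E\Delta_a\ll x\lambda^2L^{2A}\log L+\lambda x+1\ll\lambda x$.

For $t\ge y$, the Brun–Titchmarsh inequality shows that a reduced residue class modulo $q$ contains $O(\lambda t/(\varphi(q)\log y))$ primes of $[t/(1+\lambda),t]$. As $(ar,q)=1$, the sum on the right of the last display is therefore

$$\ll\frac x{\varphi(q)\log y}\sum_{s\bmod q}\int_0^\infty|\Phi_s(u)|^2\frac{du}{u^2}=\frac x{2\pi\varphi(q)\log y}\sum_{s\bmod q}\int_{\mathbf R}|F_s(t)K(t)|^2dt.\tag{4.4}$$

The equality is Plancherel's theorem for the Mellin transform, with $K(t)=\int_0^1v^{-1/2+it}e(\xi v)\,dv$.

We claim that $|K(t)|^2\ll T/(T^2+t^2)$. If $|t|\ge4\pi T$, the first derivative test on dyadic intervals gives $K(t)\ll1/|t|$. For the other $t$ we need $K(t)\ll T^{-1/2}$. This is trivial for $|\xi|\le1$, and otherwise follows by rescaling from the uniform boundedness of $\int_0^uv^{-1/2+it}e(\pm v)\,dv$. To see the boundedness, consider a dyadic range $v\asymp H\ge1$. The first derivative test bounds its contribution by $O(H^{-1/2})$ unless $H\asymp|t|$. For the $O(1)$ remaining ranges, the second derivative test gives $O(1)$.

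Thus (4.4) is $O(x\mathcal I^*q/\varphi(q))$. Mertens' estimate gives $\sum_{a\in\mathcal D_i}(4k)^{\omega(a)}/a\ll1$. So (4.3) yields $V\le NL^{o(1)}\mathcal I^*+\Delta$, with $E\Delta\ll k\lambda N$. Outside an event of probability $O(e^{-k}+k\lambda)$, it follows that $|Y_i|^2\le NL^{o(1)}(1+\mathcal I^*)$. Summing over the $L^{o(1)}$ indices $i$ finishes the proof. □

PROOF OF (A6). By Lemma 4.2, $\mathcal I^*\le L^{0.8}$ with probability $1-O(L^{-1/10})$. Lemma 4.1 with $Q=L^A$ and Lemma 4.3 then bound $|S_N(\theta)|/\sqrt N$ by $L^{0.4+o(1)}$ at all points of height at most $L^A$, outside a further event of probability $O(L^{-A})$.

Next let $Q=2^jL^A\le4Q_0$ with $j\ge1$, and apply Lemma 4.1 to the points with height in $(Q/2,Q]$. At each point of $\mathcal P'$, Lemma 3.5 and (2.4) give

$$P\{|S_N(\theta)|>2\sqrt NL^{0.4}\}\ll Q^{-30}+\exp(-L^{0.8}/16)\ll Q^{-30}.$$

The total failure probability for this $Q$ is $O(1/Q)$, and the sum over $j$ is $O(L^{-A})$. □

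**5. Proofs of Theorems 2.1, 2.2, 2.5 and Corollary 2.3.** The arithmetic now enters only through Theorem 2.6. The first lemma is the moderate deviation approximation. Its proof combines exponential tilting for martingales (cf. [8]) with the device of completing the conditional variance to a constant (cf. [2]).

LEMMA 5.1. *Fix $d\ge1$ and $B\ge2$, and let $\eta=\exp(-L^{0.1})$. Let $Y=\sum_{p>y}f(p)\beta_p$ be a finite sum with predictable $\beta_p\in\mathbf C^d$. Let $G$ be the event that $\max_p|\beta_p|$, all $|\langle Y_i,Y_j\rangle-\delta_{ij}|$ and all $|[Y_i,Y_j]|$ are at most $\eta$. Then, for $F\in\mathcal F_y$ and $0\le u_i\le L^{2/3}$,*

$$P(F\cap G\cap\{|Y_i|\ge u_i\text{ for all }i\})\le(1+O(L^{1-B}))P(F)e^{-\sum u_i^2}+O(e^{-cL^2}).$$

*The corresponding lower bound holds, even with strict inequalities $|Y_i|>u_i$, after subtracting $P(G^c)$.*

PROOF. Work conditionally on $\mathcal F_y$, and regard $\sqrt2Y$ as a martingale in $\mathbf R^{2d}$. On $G$, the sum of its conditional covariance matrices is within $C\eta$ of the identity $I$. Discard all increments from the first $p$ at which $|\beta_p|>\eta$ or the cumulative covariance fails to be at most $(1+C\eta)I$. This rule is predictable, and it discards nothing on $G$.

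Let $D_p$ be the retained increments, $\Sigma_p$ their conditional covariances, and $\Sigma=\sum\Sigma_p$. Take independent standard normal vectors $\mathbf g,\mathbf g'$, let $\delta=L^{-B-2}$, and put

$$Y'=\sum D_p+((1+C\eta)I-\Sigma)^{1/2}\mathbf g,\qquad Y''=Y'+\delta\mathbf g'.$$

On $G$ we have $|Y''-\sqrt2Y|\le L^{-B}$, except with probability $O(e^{-L^2})$.

Let $\zeta\in\mathbf C^{2d}$ with $|\zeta|\le2L^{B+4}$, and use the bilinear dot product. The conditional expectation of $e^{\zeta\cdot D_p}$ given the past equals

$$\exp\{\zeta\cdot\Sigma_p\zeta/2+O(|\zeta|^3\eta\operatorname{tr}\Sigma_p)\}.$$

The product $\Pi$ of these expectations and of the one for the step involving $\mathbf g$ is therefore $e^{\zeta\cdot\zeta/2}(1+O(\eta^{1/2}))$, with a nonrandom bound on the error. Moreover, $E(e^{\zeta\cdot Y'}/\Pi)=1$. Using this first for real $\zeta$ and then for complex $\zeta$ gives

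$$|Ee^{\zeta\cdot Y'}-e^{\zeta\cdot\zeta/2}|\ll\eta^{1/2}e^{|\operatorname{Re}\zeta|^2/2}.\tag{5.1}$$

By Fourier inversion, the density of $Y''$ at a point $x$ with $|x|\le L$ is

$$(2\pi)^{-2d}\int_{\mathbf R^{2d}}e^{-\zeta\cdot x+\delta^2\zeta\cdot\zeta/2}\,Ee^{\zeta\cdot Y'}\,dt,\qquad\zeta=x+it.$$

Replacing $Ee^{\zeta\cdot Y'}$ by $e^{\zeta\cdot\zeta/2}$ produces the $N(0,(1+\delta^2)I)$ density. By (5.1), the error from $|t|\le L^{B+4}$ is $O(\eta^{1/2}L^Ce^{-|x|^2/2})$. For larger $|t|$, both transforms are $O(e^{|x|^2/2})$ in modulus, and the factor $e^{-\delta^2|t|^2/2}$ makes the error $O(e^{-L^2-|x|^2/2})$.

Hence on $|x|\le L$ the density of $Y''$ is $1+O(L^{-B})$ times the standard normal density. Also $P\{|Y''|>L\}=O(e^{-cL^2})$, by (5.1) for real $\zeta$. Both assertions follow, since a standard complex normal variable exceeds $u$ in modulus with probability $e^{-u^2}$, and $(u_i\pm L^{-B})^2=u_i^2+O(L^{1-B})$. □

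Put $Z_N(\theta)=\sqrt NX_{(N,\theta)}$. Suppose $(N,\theta)$ is generic and $N\le N'\le2N$, with $N'\in\mathcal B_L$. Then $(N',\theta)$ is generic, and (A2) gives, w.o.p.,

$$\langle Z_N(\theta),Z_{N'}(\theta)\rangle=N+O(N\varepsilon),\qquad[Z_N(\theta),Z_{N'}(\theta)]=O(N\varepsilon).\tag{5.2}$$

Together with (2.4), this shows that

$$|Z_{N'}(\theta)-Z_N(\theta)|\le\sqrt{N/L}\quad\text{w.o.p. if }N\le N'\le N(1+L^{-4}).\tag{5.3}$$

Partition each block into integer intervals $[N_0,N_1]$ with $N_0/(3L)\le N_1-N_0\le N_0/L$, which we call *cells*. A block has $O(L^2)$ cells.

LEMMA 5.2. *If $[N_0,N_1]$ is a cell, $w=(N_0,\theta)$ is generic and $L/2\le b\le3L$, then*

$$P\Big\{\max_{N_0\le N\le N_1}|Z_N(\theta)|^2>N_0b\Big\}\ll e^{-b}.$$

PROOF. For $0\le j\le\lceil4\log_2L\rceil$, divide $(N_0,N_1]$ into $2^j$ equal intervals $I$. Let $\Gamma_I$ be the increment of $Z_{\lfloor\cdot\rfloor}(\theta)$ over $I$, divided by the square root of the length of $I$. By (A1) and (5.2), the event $G$ of Lemma 5.1 holds w.o.p. for the pair $(X_w,\Gamma_I)$.

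Let $\Gamma=\max_{j,I}(|\Gamma_I|-j)^+$. Every interval $(N_0,N]$ is a union of at most one interval from each level and a remainder to which (5.3) applies. So w.o.p.

$$\max_N|Z_N(\theta)|/\sqrt{N_0}\le|X_w|+L^{-1/2}\Big(\sqrt2+\sum_j2^{-j/2}(\Gamma+j)\Big)\le|X_w|+(4\Gamma+10)L^{-1/2}.$$

If the left side exceeds $\sqrt b$ and $\lfloor\Gamma\rfloor=m$, then $|X_w|^2\ge b-14m-49$. When $m\ge1$, we also have $|\Gamma_I|\ge m+j$ for some $I$ of some level $j$. By Lemma 5.1, the values $m\le2\sqrt L$ contribute

$$\ll e^{-b}\Big(1+\sum_{m\ge1}\sum_{j\ge0}2^je^{14m-(m+j)^2}\Big)\ll e^{-b}.$$

The same lemma gives $P\{\Gamma>2\sqrt L\}\ll L^4e^{-4L}\ll e^{-b}$. □

LEMMA 5.3. *Let $L\le b\le4L$, and let all points below be generic points of $\mathcal B_L$.*

(i) *Fix $r\ge1$. Suppose no two of $w_0,\dots,w_r$ are linked, except possibly $w_0,w_1$. Suppose that w.o.p. $|\langle X_{w_0},X_{w_1}\rangle|+|[X_{w_0},X_{w_1}]|\le1-\delta$, where $L^{-2}\le\delta\le1$. Then*

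$$P\{|X_{w_i}|^2>b\text{ for }0\le i\le r\}\ll L^{r+1}e^{-rb-\delta b/4}.$$

(ii) *If $w,w'$ are near and $1/2\le|\rho|\le1-L^{-2}$, then*

$$P\{|X_w|^2>b,\ |X_{w'}|^2>b\}\ll e^{-b-(1-|\rho|)b/2}.$$

PROOF. (i) On the event in question, there are $L$th roots of unity $\zeta_i$ such that

$$Y=\tfrac12(\zeta_0X_{w_0}+\zeta_1X_{w_1})+\sum_{i=2}^r\zeta_iX_{w_i}$$

satisfies $\operatorname{Re}Y\ge r\sqrt b(1-CL^{-2})$. For each choice of the $\zeta_i$, (A2) and (A3) give $\langle Y,Y\rangle+\operatorname{Re}[Y,Y]\le r-\delta/4$ w.o.p. Apply (2.4) and the inequality $r^2/(r-x)\ge r+x$, and sum over the $L^{r+1}$ choices.

(ii) Let $\zeta=\rho/|\rho|$ and $Y_\pm=(X_w\pm\zeta X_{w'})/\sqrt{2(1\pm|\rho|)}$. By (A1) and (A2), the event $G$ holds w.o.p. for $(Y_+,Y_-)$. We have

$$|X_w|^2+|X_{w'}|^2=(1+|\rho|)|Y_+|^2+(1-|\rho|)|Y_-|^2.$$

So the event in question implies $|Y_+|^2>2b/(1+|\rho|)-|Y_-|^2/3$. Split according to $m=\lfloor|Y_-|^2\rfloor$ and apply Lemma 5.1. The probability is

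$$\ll\sum_{m\le10L}e^{-m}e^{-2b/(1+|\rho|)+m/3}+e^{-10L}\ll e^{-2b/(1+|\rho|)},$$

which gives the stated bound. □

PROOF OF THEOREM 2.1. Suppose first that the series converges. Its terms are eventually nonincreasing, hence $o(1/N)$, so $b(N)\ge\log N$ for large $N$. Replacing $b$ by $\min(b,\frac32\log N)$ preserves convergence and enlarges the event. We may thus assume $L\le b(N)\le3L$ on $\mathcal B_L$.

To a cell $[N_0,N_1]$ attach the frequency grid of mesh $1/\lceil N_0\sqrt L\rceil$. Let $\Omega_L$ be the event that the conclusion of (A6) holds, and that the conclusion of (A1) holds at every generic point whose length is in a cell and whose frequency is in that cell's grid. Then $\sum_LP(\Omega_L^c)<\infty$, because $L$ runs over powers of 2.

Let $N$ be in the cell. By Bernstein's inequality, the second derivative of $|S_N|^2$ is at most $(2\pi N)^2M_N^2$ in modulus. Hence some grid point has $|S_N(\theta)|^2\ge(1-C/L)M_N^2$.

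Suppose $\Omega_L$ occurs and $M_N^2>\sigma^2Nb_0$, where $L\le b_0\le3L$. By (A6), that grid point has $Q_N(\theta)>2Q_0$, so $(N_0,\theta)$ is generic. By (A1), $|Z_N(\theta)|^2>N_0(b_0-C)$. Lemma 5.2 therefore yields

$$P(\Omega_L\cap\{M_N^2>\sigma^2Nb_0\text{ for some }N\in[N_0,N_1]\})\ll N_0\sqrt L\,e^{-b_0}.\tag{5.4}$$

For $b_0=b(N_0)$, monotonicity bounds the right side by a constant times the sum of $b(N)^{3/2}e^{-b(N)}$ over $N_0(1-1/L)<N\le N_0$. These ranges have bounded overlap. The Borel–Cantelli lemma proves the first half of (2.1).

Now suppose the series diverges. We may replace $b$ by $\max(b,\log N)$. Indeed, if $b(N)<\log N$ for infinitely many $N$, then for each large such $N$ the terms of the new series over $(N/2,N]$ add up to at least 1.

The cells with $b(N_0)>\frac32\log N_0$ contribute a finite amount to the series, and we discard them. Then $\sum N_0\sqrt Le^{-b(N_0)}=\infty$ over the remaining cells. This stays true if we keep only the blocks in which $\log_2L$ has one suitably chosen parity.

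Consider the points $w=(N,\theta)$ for which $N$ is the left endpoint of a retained cell, $\theta\in[1/8,3/8]$ lies in its grid, and $Q_N(\theta)\ge N^{1/4}$. They are generic. By the covering stated after (2.2), each retained cell has $\asymp N\sqrt L$ of them. Define

$$E_w=\Big\{|X_w|^2>b(N)+1,\ \ \max_p|\beta_p(w)|+|\langle X_w,X_w\rangle-1|+|[X_w,X_w]|\le\varepsilon^{1/2}\Big\}.$$

By (A1), (A2) and Lemma 5.1, $P(E_w)=(1+O(1/L))e^{-b(N)-1}$. Hence $\sum_wP(E_w)=\infty$.

Let $w,w'$ be two such points with $N\le N'$, lying in blocks with parameters $L\le L'$. If $L<L'$, or if $L=L'$ and they are not linked, we claim that

$$P(E_w\cap E_{w'})\le(1+O(1/L))P(E_w)P(E_{w'})+O(\exp(-cL'^{1.1})).\tag{5.5}$$

For $L=L'$, this follows from (A3) and Lemma 5.1 with $d=2$. For $L<L'$, put $W'=\exp(L'^{0.6})$. If $N\le W'$, then $E_w\in\mathcal F_{W'}$, and we apply Lemma 5.1 at scale $L'$ with $d=1$ and $F=E_w$. If $N>W'$, then $2L>L'^{0.6}$, so the tolerance $\varepsilon^{1/2}$ in $E_w$ is much smaller than $\exp(-L'^{0.1})$. In that case we apply (A5) and Lemma 5.1 at scale $L'$ with $d=2$. This proves (5.5). Its last term is summable over all pairs.

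It remains to fix $w$ and sum over the linked $w'\ne w$ in its block with $N'\ge N$. By (2.5), there are $O(L^2Q_0)$ of them. If $w'$ is not near $w$, or if $|\rho|<1/2$, then (A2), (A4) and Lemma 5.3(i) with $r=1$ give

$$P(E_w\cap E_{w'})\ll L^2e^{-b(N)-cL}.$$

These pairs contribute $O(P(E_w))$ in total.

For the other pairs, suppose $N'$ lies $j\ge0$ cells after $N$. By (2.6),

$$1-|\rho|\gg j/L+N^2\|\theta-\theta'\|^2\gg1/L.$$

By Lemma 5.3(ii), their total contribution is

$$\ll e^{-b(N)}\sum_{j\ge0}e^{-cj}\sum_{\theta'}\exp(-cLN^2\|\theta-\theta'\|^2)\ll P(E_w).$$

Let $\Xi$ count the events $E_w$ that occur in the blocks $L_0\le L\le L_1$. We have shown that

$$E\Xi^2\le(1+O(1/L_0))(E\Xi)^2+O(E\Xi+1).$$

Use $P\{\Xi>0\}\ge(E\Xi)^2/E\Xi^2$, and let first $L_1$ and then $L_0$ tend to infinity. It follows that infinitely many $E_w$ occur almost surely. By (A1) and the Borel–Cantelli lemma, all but finitely many of those that occur satisfy

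$$|S_N(\theta)|/(\sigma\sqrt N)\ge\sqrt{b(N)+1}-2/L>\sqrt{b(N)}.$$

This proves the second half of (2.1). □

PROOF OF THEOREM 2.2. Fix $0<\delta<1/4$, and note that $\log L=\log\log N+O(1)$ on $\mathcal B_L$. Apply (5.4) to the first cell of each block, with $b_0=\log N_0+(\frac12+\delta)\log L$. The resulting bound $O(L^{-\delta})$ is summable over $L$. So the lower limit is almost surely at most $\frac12+\delta$.

For the opposite inequality, fix $N\in\mathcal B_L$ and let $b=\log N+(\frac12-2\delta)\log L$. Take the generic points $(N,\theta)$ with $\theta$ in a grid of mesh $L^{\delta-1/2}/N$ in $[1/8,3/8]$. Their number is $n\asymp NL^{1/2-\delta}$. Let $\Xi_N$ count those with $|X_w|^2>b$, and put $\mu=ne^{-b}\asymp L^\delta$. We claim that, for all fixed $r$ and $B$,

$$E\{\Xi_N(\Xi_N-1)\cdots(\Xi_N-r+1)\}=\mu^r+O(L^{-B}).\tag{5.6}$$

By (2.5), there are $n^r(1+O(Q_0/n))$ ordered $r$-tuples with no linked pair. By (A1)–(A3) and Lemma 5.1, applied with a sufficiently large exponent, they contribute the right side of (5.6).

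Every other tuple has $s<r$ connected components under linking. Choose a linked pair in it, one that is not near if possible, and one point from each other component. Apply Lemma 5.3(i) to these $s+1$ points.

There are $O(n^sQ_0^r)$ tuples in which some linked pair is not near. By (A4), each has probability $O(L^{s+1}e^{-sb-cL})$. There are $O(n^sL^r)$ tuples in which all linked pairs are near. For these, (A2) gives $1-|\rho|\gg L^{2\delta-1}$, so each has probability $O(L^{s+1}\exp(-sb-cL^{2\delta}))$. Both contributions are $O(L^{-B})$, which proves (5.6).

By (5.6), each fixed moment of $\Xi_N-\mu$ differs by $o(1)$ from the corresponding central moment of a Poisson variable with mean $\mu$. Hence

$$P\{\Xi_N=0\}\le\mu^{-2r}E(\Xi_N-\mu)^{2r}\ll\mu^{-r}\ll L^{-6}$$

when $r\ge6/\delta$.

Choose $O(L^5)$ lengths $N$ in the block such that every $N'\in\mathcal B_L$ lies in one of the intervals $[N,N(1+L^{-4})]$. Almost surely, for large $L$, all the chosen lengths have $\Xi_N>0$. By (5.3), (A1) and the Borel–Cantelli lemma,

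$$M_{N'}^2/(\sigma^2N')\ge\log N'+(\tfrac12-2\delta)\log L-C$$

for all large $N'$, almost surely. Let $\delta$ decrease to 0 along a sequence. □

PROOF OF COROLLARY 2.3. By Theorems 2.1 and 2.2, the ratio in Theorem 2.2 almost surely has upper limit $5/2$ and lower limit $1/2$. Since $|M_{N+1}-M_N|\le1$, its successive differences tend to 0. Its limit points therefore fill $[1/2,5/2]$. Taking square roots gives the assertion. □

PROOF OF THEOREM 2.5. Take $\mathcal S=\mathbf Z_+$ and $X_w=N^{-1/2}\sum_{W<n\le N}f(n)e(n\theta)$, and index the martingales and the filtration by integers instead of primes. It suffices to verify (A1)–(A6).

Property (A1) is immediate. The brackets are now nonrandom geometric sums divided by $\sqrt{NN'}$. Within a block they differ by $O(W/N)$ from $\rho$, evaluated at $\theta'$ or $-\theta'$, unless they vanish. A geometric sum with frequency $\alpha$ and at most $N$ terms has modulus at most $\min(N,1/(2\|\alpha\|))\le N/Q_N(\alpha)$. Together with (2.6), this gives (A2)–(A5).

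The proof of Lemma 4.1 applies, because a sum of $m$ terms has fourth moment at most $3m^2$. Taking $Q=2Q_0$ in that lemma and applying (2.4) at each point of $\mathcal P'$ gives (A6). □
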